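\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\fW}{{}^f W}
\newcommand{\bc}{\mathbf c}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[Andersen's Conjecture]{Counterexamples to Andersen's Conjecture in Almost All Lie Types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Andersen's conjecture predicts that tilting modules in the lowest $p^2$-alcove have the same characters as their quantum analogues. We prove that it fails in all large characteristics for every simple group not of type $A_1$, $A_2$, $B_2$, $G_2$ or $B_3$. For $SL_n$ it fails whenever $p\geq n\geq 4$.
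\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simple, simply connected algebraic group in characteristic $p>0$, with Coxeter number $h$ and highest coroot $\alpha_0^\vee$. For each dominant weight $\lambda$ there is an indecomposable tilting module $T(\lambda)$ over $G$, and another one, $T_q(\lambda)$, over the quantum group at a complex primitive $p$th root of unity. The characters of the $T_q(\lambda)$ were found by Soergel \cite{S1,S2}. Andersen \cite{A} proposed that they give the characters of the $T(\lambda)$ throughout the lowest $p^2$-alcove:

\vspace{2mm}\noindent
{\bf Conjecture.} {\em If $p\geq h$ and $\langle\lambda+\rho,\alpha_0^\vee\rangle<p^2$, then $\ch T(\lambda)=\ch T_q(\lambda)$.}
\vspace{2mm}

This is known for $SL_2$, see \cite{D1}, and for $SL_3$ with $p\geq5$, see \cite{J,P}. For $p\geq 2h-2$ the conjecture implies Lusztig's character formula, so Williamson's examples \cite{W} rule it out for certain primes in large rank. They say nothing about a fixed group and large $p$, where Lusztig's formula is true \cite{AJS}, and this form of the conjecture is recorded as open in \cite{LW}. Speyer and Williamson have recently announced explicit counterexamples, as reported in \cite{X}. We have not seen their examples, which may overlap with part (ii) below.

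In this paper we treat all Lie types by one argument, and we find the smallest rank in which the conjecture fails in type $A$.

\vspace{2mm}\noindent
{\bf Main Theorem.}
{\em
\begin{enumerate}
\item[(i)] Suppose that $G$ is not of type $A_1$, $A_2$, $B_2$, $G_2$ or $B_3$. There are constants $c\leq 1/2$ and $C$, depending only on the root system, such that for every sufficiently large $p$ some dominant weight $\lambda$ satisfies
$$\langle\lambda+\rho,\alpha_0^\vee\rangle\leq cp^2+Cp\qquad\text{and}\qquad \ch T(\lambda)\neq \ch T_q(\lambda).$$
\item[(ii)] The Conjecture fails for $SL_n$ for every $n\geq4$ and every prime $p\geq n$.
\end{enumerate}
}
\vspace{2mm}

The following values of $c$ can be taken in (i):
$$
\begin{array}{c|c|c|c|c|c}
A_{n-1}\ (n\geq4)& B_n,D_n\ (n\geq4)& C_n\ (n\geq3)& F_4,E_6&E_7&E_8\\ \hline
1/\lfloor n/2\rfloor&1/\lfloor n/2\rfloor&1/(2\lfloor n/3\rfloor)&1/2&1/3&1/5
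\end{array}
$$
The examples in (ii) are explicit. For $SL_4$ and $p=5$, for instance, $\ch T_q(2\varpi_1+10\varpi_2+2\varpi_3)$ occurs in $\ch T(\varpi_1+16\varpi_2+\varpi_3)$. We do not decide the types $B_2$, $G_2$ and $B_3$, and we do not make the lower bound on $p$ in (i) explicit.

The proof uses the two-sided cells of the affine Weyl group. By a theorem of Bezrukavnikov \cite{B1,B2}, each cell contains a copy of the representation category of the reductive centralizer $F$ of a unipotent element. We show that agreement of modular and quantum characters forces the irreducible $F$-modules in the corresponding range to have dimension prime to $p$. For a suitable $F$, an irreducible module of dimension divisible by $p$ appears long before the wall of the $p^2$-alcove.

The use of partial traces to control dimensions goes back to Benson and Carlson \cite{BC}. A connection between tilting modules for $G$ and for the groups $F$ was conjectured by Achar, Hardesty and Riche \cite{AHR}, and was established for Frobenius kernel cohomology by Achar and Hardesty \cite{AH}. These papers are the closest to ours in spirit, although we do not use their results.

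Section~\ref{SPrelim} collects the facts we need on parity sheaves and cells. Section~\ref{SDim} contains the restriction on dimensions, and Section~\ref{SUni} applies it to prove part (i). In Section~\ref{SA} we make an exact computation for $SL_4$ and deduce part (ii).

\section{Preliminaries}\label{SPrelim}

\subsection{General notation}
Let $R$ be the root system of $G$ and $W_f$ its Weyl group. We number the fundamental weights $\varpi_i$ as in Bourbaki. On the real span of $R$ we use the $W_f$-invariant norm
$$\|\xi\|:=\max_{\alpha\in R}|\langle\xi,\alpha^\vee\rangle|.$$
If $\xi$ is dominant then $\|\xi\|=\langle\xi,\alpha_0^\vee\rangle$. In particular $\|\rho\|=h-1$.

Let $W:=W_f\ltimes\Z R$ be the affine Weyl group, with Bruhat order $\leq$. Denote by $\fW$ the set of $w\in W$ which are shortest in $W_fw$. For $w\in\fW$, the weight $w\cdot0:=p\,w(\rho/p)-\rho$ is dominant when $p\geq h$.

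For $w\in W$ put $|w|:=\|w(0)\|$. For each $r$ there are finitely many $w$ with $|w|\leq r$. We have
\begin{equation}\label{ENorm}
|xy|\leq|x|+|y|,\qquad z\leq w\ \Rightarrow\ |z|\leq|w|,\qquad \|w\cdot0+\rho\|\leq p|w|+h-1 .
\end{equation}
The middle statement holds because $z(0)$ lies in the convex hull of $W_f\,w(0)$.

Throughout, $K:=\overline{\mathbb Q}_p$, and $G_K$ is the adjoint group over $K$ with root system $R$.

\subsection{Parity sheaves and tilting characters}
Let $\Fl$ be the affine flag variety of the group Langlands dual to $G_K$, over the algebraic closure of a finite field of characteristic different from $p$. Its Iwahori orbits are labelled by $W$. We work with Iwahori-equivariant \'etale complexes with coefficients in $\Z_p$ or $K$, and write $*$ for convolution. Morphisms always have degree zero. Extension of scalars from $\Z_p$ to $K$ is written $\F\mapsto K\F$.

Let $\IC_w$ be the simple perverse sheaf over $K$ labelled by $w$. A {\em semisimple complex} is a direct sum of shifts of the $\IC_w$. Let $\E_w$ be the indecomposable parity complex over $\Z_p$ labelled by $w$. The following facts are standard, see \cite{JMW}, \cite[\S4]{JW} and \cite[Part III]{RW}.
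\begin{enumerate}
\item[(P1)] Parity complexes form a Krull--Schmidt category, closed under $*$, whose indecomposable objects are the shifts of the $\E_w$. Its endomorphism rings are finitely generated $\Z_p$-modules. If $\ell(xy)=\ell(x)+\ell(y)$, then $\E_{xy}$ is a summand of $\E_x*\E_y$.
\item[(P2)] $K\E_w$ is the direct sum of $\IC_w$ and shifts of some $\IC_z$ with $z<w$. If $s$ is a simple reflection with $sw<w$, then $sz<z$ for all these $z$.
\item[(P3)] For fixed $w$, we have $K\E_w=\IC_w$ for all sufficiently large $p$.
\end{enumerate}
By (\ref{ENorm}), a convolution of complexes supported on the orbits with $|z|\leq r$ and $|z|\leq r'$ is supported on the orbits with $|z|\leq r+r'$.

Call a semisimple complex {\em $f$-negligible} if it involves only $\IC_z$ with $z\notin\fW$. Such complexes are stable under right convolution with semisimple complexes. By (P2), $K\E_w$ is $f$-negligible for $w\notin\fW$.

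Let $a_{z,w}$ be the total multiplicity of all shifts of $\IC_z$ in $K\E_w$. The tilting characters of $G$ are given by the antispherical $p$-canonical basis \cite{RW,AMRW}, and those of the quantum group by the antispherical Kazhdan--Lusztig basis \cite{S1,S2}. Together these results give:

\begin{Theorem}\label{TChar}
Let $p>h$, and assume that $G$ is of type $A$ or that $p$ is sufficiently large. Then for all $w\in\fW$,
$$\ch T(w\cdot0)=\sum_{z\in\fW}a_{z,w}\ch T_q(z\cdot0).$$
\end{Theorem}

We say that $w\in\fW$ is {\em ordinary} if $\ch T(w\cdot0)=\ch T_q(w\cdot0)$. By the theorem, this means that $K\E_w$ is the direct sum of $\IC_w$ and an $f$-negligible complex.

\subsection{Cells and truncated convolution}\label{SSCells}
We use Lusztig's function $a:W\to\Z_{\geq0}$, see \cite{L1}. If a shift of $\IC_z$ is a summand of a convolution of semisimple complexes one of which is $\IC_x$, then $a(z)\geq a(x)$.

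Fix a unipotent element $u\in G_K$ and a maximal reductive subgroup $F$ of its centralizer. Let $\bc$ be the two-sided cell attached to $u$ by Lusztig \cite{L1}, let $a$ be the value of the $a$-function on $\bc$, and put
$$\bc^f:=\bc\cap\fW\cap(\fW)^{-1}.$$
For a semisimple complex $\F$, let $\tau^i(\F)$ be the sum of the isotypic components of type $\IC_z$, $z\in\bc^f$, in the perverse cohomology sheaf ${}^p\!H^i(\F)$. Then $\tau^i$ is an additive functor which kills $f$-negligible complexes.

Let $\mathcal A$ be the category of direct sums of the $\IC_z$ with $z\in\bc^f$. By \cite{L2}, it is monoidal under {\em truncated convolution}
$$\F\odot\F':=\tau^a(\F*\F').$$
The associativity constraint comes from natural isomorphisms
\begin{equation}\label{EAssoc}
(\F\odot\F')\odot\F''\cong\tau^{2a}(\F*\F'*\F'')\cong\F\odot(\F'\odot\F'').
\end{equation}
For $\varphi\in\End(\F*\F')$ and $\psi\in\End(\F'*\F'')$, these identify $\tau^{2a}(\varphi*\id)$ with $\tau^a(\varphi)\odot\id$, and $\tau^{2a}(\id*\psi)$ with $\id\odot\,\tau^a(\psi)$. The unit object is $\IC_d$, where $d$ is the distinguished involution in $\bc^f$.

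For a $G_K$-module $V$, let $Z(V)$ be Gaitsgory's central sheaf \cite{G}. Convolution with $Z(V)$ preserves perversity. The sheaf $Z(V)$ is supported on the orbits with $|z|\leq\max\|\nu\|$, where $\nu$ runs over the weights of $V$.

\begin{Theorem}\label{TBez} {\rm \cite{B1,B2}}
There is a monoidal equivalence $\operatorname{Rep}F\cong\mathcal A$. Write $\IC_{w_X}$ for the image of an irreducible $F$-module $X$. If $V$ is a $G_K$-module and $X$ is a constituent of $V|_F$, then $\IC_{w_X}$ is a composition factor of $Z(V)*\IC_d$.
\end{Theorem}

\begin{Corollary}\label{CSize}
If all weights of $V$ have norm at most $r$ and $X$ is a constituent of $V|_F$, then $|w_X|\leq r+|d|$.
\end{Corollary}

\section{Dimensions of representations of the centralizer}\label{SDim}

We keep the notation of \S\ref{SSCells} and identify $\mathcal A$ with $\operatorname{Rep}F$. In this section $p$ is large enough for Theorem~\ref{TChar} to apply.

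\subsection{An integrality property}

\begin{Lemma}\label{LEigen}
Let $X,X',Y$ be irreducible $F$-modules. Let $e\in\End_F(X\otimes Y)$ be an idempotent with image isomorphic to $X'$, and let $e'\in\End_F(Y\otimes Y^*)$ be the projection onto the invariants. Then
$$\frac{\dim X'}{\dim X\,\dim Y}$$
is an eigenvalue of the endomorphism $(\id\otimes e')(e\otimes\id)$ of $X\otimes Y\otimes Y^*$.
\end{Lemma}
\begin{proof}
The endomorphism preserves the subspace $X\otimes(Y\otimes Y^*)^F\cong X$. It acts there as $(\dim Y)^{-1}$ times the partial trace of $e$ over $Y$. By Schur's lemma this partial trace is a scalar. Its trace on $X$ is the trace of $e$, which is $\dim X'$.
\end{proof}

\begin{Proposition}\label{PInt}
Let $X,X',Y$ be irreducible $F$-modules such that $X'$ occurs in $X\otimes Y$, and let $r\geq\max(|w_Y|,|w_{Y^*}|)$. Assume that:
\begin{enumerate}
\item[(a)] $K\E_z=\IC_z$ for all $z\in W$ with $|z|\leq2r$;
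\item[(b)] every $z\in\fW$ with $|z|\leq|w_X|+r$ is ordinary.
\end{enumerate}
If $p$ divides $\dim X$, then $p$ divides $\dim X'$.
\end{Proposition}
\begin{proof}
Put $x:=w_X$, $x':=w_{X'}$, $y:=w_Y$ and $y':=w_{Y^*}$. By (a), $K\E_y=\IC_y$ and $K\E_{y'}=\IC_{y'}$. By (b), $K\E_x$ is the sum of $\IC_x$ and an $f$-negligible complex. The latter stays $f$-negligible after right convolution, so it is invisible to the functors $\tau^i$. Hence we have ring homomorphisms
\begin{align*}
\tau^a&:\End(\E_x*\E_y)\to\End_F(X\otimes Y),\\
\tau^a&:\End(\E_y*\E_{y'})\to\End_F(Y\otimes Y^*),\\
\tau^{2a}&:\End(\E_x*\E_y*\E_{y'})\to\End_F(X\otimes Y\otimes Y^*),
\end{align*}
which are compatible in the sense of (\ref{EAssoc}).

Decompose $\E_x*\E_y$ into shifts of the $\E_z$. Every $z$ which occurs has $|z|\leq|x|+r$. So either $K\E_z$ is $f$-negligible, or by (b) it is the sum of $\IC_z$ and an $f$-negligible complex. Since $X'$ occurs in $X\otimes Y$, the complex $\IC_{x'}[-a]$ is a summand of $K(\E_x*\E_y)$. Therefore $\E_{x'}[-a]$ is a summand of $\E_x*\E_y$. If $\tilde e$ is a projection onto it, then $e:=\tau^a(\tilde e)$ is an idempotent with image $X'$.

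In the same way, (a) shows that $\E_d[-a]$ is a summand of $\E_y*\E_{y'}$. If $\tilde e'$ is a projection onto it, then $e':=\tau^a(\tilde e')$ is an idempotent whose image is the trivial module. So $e'$ is the projection onto the invariants of $Y\otimes Y^*$.

The element $(\id*\tilde e')(\tilde e*\id)$ lies in a ring which is finitely generated as a $\Z_p$-module. So it satisfies a monic polynomial over $\Z_p$, and the same is true of its image $(\id\otimes e')(e\otimes\id)$ under $\tau^{2a}$. By Lemma~\ref{LEigen}, the rational number $\dim X'/(\dim X\dim Y)$ is integral over $\Z_p$. The proposition follows.
\end{proof}

\subsection{An upper bound for the first discrepancy}
A cocharacter of $G_K$ will be identified with its dominant conjugate.

\begin{Theorem}\label{TBound}
Suppose that the identity component $F^\circ$ has a connected normal subgroup $H$ of type $A_1$, and let $\gamma$ be the coroot of $H$, viewed as a dominant cocharacter of $G_K$. Let $\omega$ be a dominant weight with $\langle\omega,\gamma\rangle>0$. Then there is a constant $C$ such that, for all sufficiently large $p$, some $z\in\fW$ is not ordinary and satisfies
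$$\|z\cdot0+\rho\|\leq\frac{\|\omega\|}{\langle\omega,\gamma\rangle}\,p^2+Cp.$$
\end{Theorem}
\begin{proof}
After replacing $\omega$ by a multiple, we may assume that $\omega\in\Z R$. Let $V$ be the irreducible $G_K$-module of highest weight $\omega$, and put
$$k:=\langle\omega,\gamma\rangle,\qquad r:=\|\omega\|+|d|.$$
These numbers do not depend on $p$. By (P3), condition (a) of Proposition~\ref{PInt} holds once $p$ is large. We also assume that $p$ is odd.

Write $L(i)$ for the irreducible $SL_2$-module of dimension $i+1$. The largest weight of $H$ on $V$ is $k$, so $V|_H$ contains $L(k)$. Let $m$ be the least even integer with $mk\geq p-1$, so that $m\leq p/k+2$. The module $L(k)^{\otimes m}$ contains $L(2i)$ whenever $0\leq2i\leq mk$. Hence $V^{\otimes m}|_H$ contains $L(p-1)$.

An irreducible $F^\circ$-module is isotypic over $H$, and the $F^\circ$-constituents of an irreducible $F$-module all have the same dimension. It follows that $V^{\otimes m}|_F$ has a constituent of dimension divisible by $p$.

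Let $j$ be minimal such that $V^{\otimes j}|_F$ has a constituent $X$ of dimension divisible by $p$. Then $1\leq j\leq m$. There are constituents $X'$ of $V^{\otimes(j-1)}|_F$ and $Y$ of $V^*|_F$ such that $X$ occurs in $X'\otimes Y^*$, or equivalently $X'$ occurs in $X\otimes Y$. By minimality, $p$ does not divide $\dim X'$. Corollary~\ref{CSize} gives
$$|w_Y|\leq r,\qquad|w_{Y^*}|\leq r,\qquad|w_X|\leq m\|\omega\|+|d|.$$
So condition (b) of Proposition~\ref{PInt} must fail. That is, some $z\in\fW$ with
$$|z|\leq m\|\omega\|+|d|+r\leq\frac{\|\omega\|}{k}\,p+3\|\omega\|+2|d|$$
is not ordinary. Now apply (\ref{ENorm}).
\end{proof}

\section{Choice of the unipotent element}\label{SUni}

For each type in part (i) of the Main Theorem, we give $u$, $H$ and $\omega$ such that $\|\omega\|/\langle\omega,\gamma\rangle$ is at most the constant $c$ listed in the Introduction. The structure of the reductive centralizers is taken from \cite[\S13.1]{C}.

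\subsection{Classical types}\label{SSClass}
We describe $u$ by its Jordan type on the natural module, and use the standard coordinates for weights and cocharacters. In each case $H$ acts on the multiplicity space of the largest Jordan blocks.

For $SL_n$ with $n\geq4$, let $k:=\lfloor n/2\rfloor$ and take the Jordan type $(k^2,1^{n-2k})$. Then $H$ comes from $SL_2$, and $\gamma=(1^k,0^{n-2k},(-1)^k)$. For $\omega=\varpi_k$ we have $\|\omega\|=1$ and $\langle\omega,\gamma\rangle=k$.

For $SO_N$ with $N\in\{2n,2n+1\}$ and $n\geq4$, let $k:=\lfloor n/2\rfloor$ and take the Jordan type $((2k)^2,1^{N-4k})$. Then $H$ comes from $Sp_2$, and $\gamma=(1^{2k},0^{n-2k})$. If $N=4k$ there are two classes of this Jordan type, and we take the one which gives this $\gamma$. For $\omega=(\frac12,\dots,\frac12)$ we have $\|\omega\|=1$ and $\langle\omega,\gamma\rangle=k$.

For $Sp_{2n}$ with $n\geq3$, let $k:=\lfloor n/3\rfloor$ and take the Jordan type $((2k)^3,1^{2n-6k})$. Then $H$ comes from $SO_3$, whose coroot has weights $2,0,-2$ on the natural module. So $\gamma=(2^{2k},0^{n-2k})$. For $\omega=\varpi_{2k}$ we have $\|\omega\|=2$ and $\langle\omega,\gamma\rangle=4k$.

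\subsection{Exceptional types}\label{SSExc}
Let $L$ be the Levi subgroup obtained by deleting the node $i$ in the table below, and let $u$ be a regular unipotent element of $L$.
$$
\begin{array}{c|c|c|c|c}
G&i&L&\|\varpi_i\|&\langle\varpi_i,\varpi_i^\vee\rangle\\ \hline
F_4&3&A_2+\tilde A_1&3&6\\
E_6&4&2A_2+A_1&3&6\\
E_7&4&A_3+A_2+A_1&4&12\\
E_8&4&A_4+A_2+A_1&6&30
\end{array}
$$
In all four cases $F^\circ$ is of type $A_1$, and we take $H=F^\circ$. We may choose $F$ to contain the one-dimensional torus $Z(L)^\circ$, which is then a maximal torus of $H$. The cocharacter lattice of this torus is generated by the fundamental coweight $\varpi_i^\vee$. So $\gamma$ is a positive integer multiple of $\varpi_i^\vee$, and for $\omega=\varpi_i$ we get
$$\frac{\|\omega\|}{\langle\omega,\gamma\rangle}\leq\frac{\|\varpi_i\|}{\langle\varpi_i,\varpi_i^\vee\rangle}.$$

Theorem~\ref{TBound}, applied to the data of \S\S\ref{SSClass},\,\ref{SSExc}, proves part (i) of the Main Theorem.

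\section{Special linear groups}\label{SA}

Until \S\ref{SSFinal}, let $G=SL_4$ and $p\geq5$. We replace truncated convolution by a functor which can be handled for all these primes. The resulting recursion is the one for Jones--Wenzl projectors, familiar from dihedral Soergel calculus \cite{E}.

\subsection{A chain in the affine Weyl group}
The simple reflections are $s_0,s_1,s_2,s_3$, where $s_0$ is the affine one. Put $J_n:=\{s_1,s_3\}$ for even $n$ and $J_n:=\{s_0,s_2\}$ for odd $n$. Let $u_n$ be the product of the two commuting elements of $J_n$, and set
$$x_n:=s_0u_0u_1\cdots u_n\qquad(n\geq0).$$
In this word, both neighbours of a letter occur between any two consecutive occurrences of that letter. So the word is reduced and $x_n$ is fully commutative. It has length $2n+3$, lies in $\fW$, and has right descent set $J_n$.

For a fully commutative element $z$ of an affine Weyl group, $a(z)$ is the largest number of pairwise commuting simple reflections forming a consecutive subword of a reduced word for $z$, see \cite{Sh}. Hence $a(x_n)=2$. On the other hand, if $z$ is not fully commutative, then some reduced word for $z$ contains a subword $sts$ with $s,t$ adjacent, and so $a(z)\geq a(sts)=3$.

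\begin{Lemma}\label{LChain}
Let $z\in\fW$ satisfy $a(z)\leq2$, and suppose that both elements of $J_n$ are right descents of $z$. Then $z=x_j$ for some $j\equiv n\pmod 2$.
\end{Lemma}
\begin{proof}
The element $z$ is fully commutative. Write $z=z'u_n$, with lengths adding. Then $z'\in\fW$ is fully commutative, and $z'\neq1$ because $u_n\notin\fW$. The right descents of $z'$ lie in $J_{n+1}$. If both elements of $J_{n+1}$ are descents, we are done by induction on the length.

Otherwise $z'=z''s$, where $s$ is the only right descent of $z'$. Suppose that $z''$ has a right descent $t$. Then $t$ does not commute with $s$, so $t\in J_n$, and some reduced word for $z$ contains $tst$. This is impossible. Thus $z'=s=s_0$ and $z=x_0$.
\end{proof}

Represent $\rho$ by $(3,2,1,0)$. For $n=0,1,2,3$, the weights $x_n\cdot0+\rho$ are
\begin{align*}
&(p+1,\,3,\,0,\,2-p),&&(p+2,\,p,\,3-p,\,1-p),\\
&(p+3,\,p+1,\,2-p,\,-p),&&(2p,\,p+2,\,1-p,\,3-2p),
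\end{align*}
and replacing $n$ by $n+4$ adds $(p,p,-p,-p)$. Therefore
\begin{equation}\label{EWeights}
x_n\cdot0=
\begin{cases}
\varpi_1+\big(\tfrac{(n+3)p}{2}-4\big)\varpi_2+\varpi_3&\text{if }n\equiv1\pmod4,\\[1mm]
(p-3)\varpi_1+\tfrac{(n+1)p}{2}\varpi_2+(p-3)\varpi_3&\text{if }n\equiv3\pmod4.
\end{cases}
\end{equation}

\subsection{A biadjoint pair of functors}
Let $\pi_n:\Fl\to\Fl_n$ be the projection to the partial flag variety of type $J_n$. It is smooth and proper, with fibres $\mathbb P^1\times\mathbb P^1$. The orbits in $\Fl_n$ are labelled by the $z\in W$ having both elements of $J_n$ as right descents. The functor $\pi_n^*[2]$ takes simple perverse sheaves and indecomposable parity complexes to the objects with the same labels on $\Fl$; for parity complexes see \cite[Lemma A.5]{ACR}. We use the notation $\IC_z$ and $\E_z$ on $\Fl_n$ as well.

Write $\Theta$ for either of the two functors $(\pi_{n+1})_*\pi_n^*[2]$. After pulling back to $\Fl$, it becomes right convolution with $\E_s*\E_t$, where $J_{n+1}=\{s,t\}$. By Poincar\'e duality the two functors are biadjoint, over $\Z_p$ as well as over $K$. Let $\eta:\id\to\Theta\Theta$ and $\varepsilon:\Theta\Theta\to\id$ be the units and counits. For $\varphi\in\End(\Theta\F)$, define
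$$\tr(\varphi):=\varepsilon\circ\Theta(\varphi)\circ\eta\in\End(\F).$$

The composite $\varepsilon\eta$ is multiplication by the integral, along a fibre of $\pi_n$, of the Euler class of the relative tangent bundle of $\pi_{n+1}$. This bundle is a sum of two line bundles. Each element of $J_{n+1}$ is adjacent to both elements of $J_n$, so both line bundles have bidegree $(-1,-1)$ on the fibre. Hence
\begin{equation}\label{ELoop}
\tr(\id)=2.
\end{equation}

Call a semisimple complex {\em negligible} if every $\IC_z$ involved has $z\notin\fW$ or $a(z)\geq3$. The functors $\Theta$ preserve negligible complexes. So they, their adjunctions and the maps $\tr$ pass to the quotient of the category of semisimple complexes by the morphisms which factor through negligible ones. We write $\equiv$ for isomorphism in this quotient.

Put $M_j:=\IC_{x_j}$ and $M_{-1}:=0$. By Lemma~\ref{LChain}, the $M_j$ with $j\geq0$ are the only simple perverse sheaves on the varieties $\Fl_n$ which are not negligible. In the quotient, $\End(M_j)=K$, and there are no nonzero morphisms between different $M_j$.

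\begin{Lemma}\label{LFusion}
For $n\geq0$ we have $\Theta M_n\equiv M_{n+1}\oplus M_{n-1}$.
\end{Lemma}
\begin{proof}
Let $J_{n+1}=\{s,t\}$. On $\Fl$, the complex $\IC_{x_n}*\IC_s$ is a direct sum of unshifted $\IC_z$ with $zs<z$ and $\ell(z)$ even. If such a $z$ also has $zt<z$, then $\IC_z$ is negligible by Lemma~\ref{LChain}, because the $x_j$ have odd length. For the other $z$, the complex $\IC_z*\IC_t$ is perverse.

So $\Theta M_n\equiv\bigoplus_jM_j^{\oplus m_{jn}}$, without shifts. By adjunction in the quotient category,
$$m_{jn}=\dim\Hom(M_j,\Theta M_n)=\dim\Hom(\Theta M_j,M_n)=m_{nj}.$$
Comparing supports gives $m_{n+1,n}=1$, and $m_{jn}=0$ for $j>n+1$. The lemma follows by symmetry.
\end{proof}

Given $\iota:\F'\to\Theta\F$ and $\sigma:\Theta\F\to\F'$, define their adjoints
$$\hat\iota:=\varepsilon\circ\Theta(\iota):\Theta\F'\to\F,\qquad \hat\sigma:=\Theta(\sigma)\circ\eta:\F\to\Theta\F'.$$
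The definition of $\tr$ and the triangle identities give
\begin{equation}\label{EMate}
\hat\iota\hat\sigma=\tr(\iota\sigma),\qquad\tr(\hat\sigma\hat\iota)=\sigma\iota.
\end{equation}

\begin{Lemma}\label{LTrace}
For $n\geq1$, the projection of $\Theta M_{n-1}$ onto $M_n$ has trace $c_n:=(n+1)/n$.
\end{Lemma}
\begin{proof}
Denote this trace by $t_n$. Since $\Theta M_0\equiv M_1$, we have $t_1=2$ by (\ref{ELoop}).

Let $\iota:M_n\to\Theta M_{n-1}$ and $\sigma:\Theta M_{n-1}\to M_n$ be the inclusion and the projection. By (\ref{EMate}), $\hat\iota\hat\sigma=t_n$ and $\tr(\hat\sigma\hat\iota)=1$. If $t_n\neq0$, then $t_n^{-1}\hat\sigma\hat\iota$ is the projection of $\Theta M_n$ onto $M_{n-1}$, and it has trace $t_n^{-1}$. Lemma~\ref{LFusion} and (\ref{ELoop}) then give $t_{n+1}=2-t_n^{-1}$. By induction $t_n=c_n$.
\end{proof}

\subsection{The counterexample for $SL_4$}

\begin{Proposition}\label{PParity}
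We have $K\E_{x_n}\equiv M_n$ for $0\leq n<p$, and
$$K\E_{x_p}\equiv M_p\oplus M_{p-2}.$$
\end{Proposition}
\begin{proof}
By (P2) we have $K\E_{x_0}\equiv M_0$. By (P1), $\E_{x_{n+1}}$ is a summand of $\Theta\E_{x_n}$ for every $n$. In particular $K\E_{x_1}\equiv M_1$.

Let $1\leq n\leq p-2$, and assume the claim for $n-1$ and $n$. Choose an inclusion $\iota:\E_{x_n}\to\Theta\E_{x_{n-1}}$ and a projection $\sigma$ with $\sigma\iota=\id$, both defined over $\Z_p$. By (\ref{EMate}) and Lemma~\ref{LTrace}, the element $\hat\iota\hat\sigma\in\End(\E_{x_{n-1}})$ acts on $M_{n-1}$ by $c_n$, which is a unit in $\Z_p$. The ring $\End(\E_{x_{n-1}})$ is local and finite over $\Z_p$, so $\hat\iota\hat\sigma$ is invertible.

Thus $\E_{x_{n-1}}$ is a summand of $\Theta\E_{x_n}$. By the Krull--Schmidt property, so is $\E_{x_{n-1}}\oplus\E_{x_{n+1}}$. Lemma~\ref{LFusion} now gives $K\E_{x_{n+1}}\equiv M_{n+1}$. This proves the first assertion.

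By Lemma~\ref{LFusion} again, $K\E_{x_p}$ is equivalent either to $M_p$ or to $M_p\oplus M_{p-2}$. Suppose that it is equivalent to $M_p$, and let $e\in\End(\Theta\E_{x_{p-1}})$ be a projection onto $\E_{x_p}$. Then $\tr(e)\in\End(\E_{x_{p-1}})$ acts on $M_{p-1}$ by $c_p=(p+1)/p$. This is not integral over $\Z_p$, which contradicts (P1).
\end{proof}

\subsection{The groups $SL_n$}\label{SSFinal}
The following theorem completes the proof of the Main Theorem.

\begin{Theorem}
Let $p\geq n\geq4$.
\begin{enumerate}
\item[(i)] For $SL_4$, the character $\ch T_q(x_{p-2}\cdot0)$ has coefficient $1$ in the expansion of $\ch T(x_p\cdot0)$ in quantum tilting characters.
\item[(ii)] Let $\lambda$ be the weight of $SL_n$ given by the formula {\rm(\ref{EWeights})} for $x_p\cdot0$. Then $\langle\lambda+\rho,\alpha_0^\vee\rangle<p^2$ and $\ch T(\lambda)\neq\ch T_q(\lambda)$.
\end{enumerate}
\end{Theorem}
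\begin{proof}
Note that $p\geq5$. Proposition~\ref{PParity} gives $a_{x_{p-2},x_p}=1$, so (i) follows from Theorem~\ref{TChar}.

For (ii), let $L$ be the Levi subgroup of $SL_n$ with simple roots $\alpha_1,\alpha_2,\alpha_3$. The sum of the weight spaces of $T(\lambda)$ with weights in $\lambda+\sum_{i\leq3}\Z\alpha_i$ is the indecomposable tilting $L$-module of highest weight $\lambda$, see \cite[Proposition 1.5]{D1}. The same holds for $T_q(\lambda)$, see \cite[\S4.2]{D2}. By (i), these two truncations have different characters. Hence $\ch T(\lambda)\neq\ch T_q(\lambda)$.

Finally, by (\ref{EWeights}), the number $\langle\lambda+\rho,\alpha_0^\vee\rangle$ equals $p(p+3)/2+n-3$ if $p\equiv1\pmod4$, and $p(p+5)/2+n-7$ if $p\equiv3\pmod4$. Since $p\geq5$ and $n\leq p$, both are at most $(p^2+7p-14)/2$, which is less than $p^2$.
\end{proof}

\end{document}
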